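\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{coro}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{deff}{Definition}[section]
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\ii{\mathrm{i}}
\newcommand\dd{\mathrm{d}}
\newcommand\mc[1]{\mathcal{#1}}
\newcommand\DD{\mathcal{D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\im}{Im}

\title{Complex Singularities and a Converse of Noether's Theorem in Classical Field Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the analytic conserved quantities of the Klein--Gordon equation $\Box\varphi+V'(\varphi)=0$ on a closed Riemannian manifold, for every polynomial potential $V$ of degree at least three. Near the vacuum, or near a spatially homogeneous periodic solution, each of them is a function of the energy and of the momenta of the Killing fields. No locality is assumed, and there is no generic condition on the mass or on the metric. Only three pairs (manifold, degree) are excluded, and for each of them the conformally invariant equation is a counterexample. The proof rests on exponentially small resonant amplitudes, which are computed from the singularities of the homogeneous solutions in complex time.
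\end{abstract}

\section*{Introduction}

Let $\Sigma$ be a closed connected smooth Riemannian manifold of dimension $n\ge1$ and let $V$ be a real polynomial of degree $d\ge3$. We are interested in the equation
\begin{equation}\label{E}\tag{$E_V$}
\partial_t^2\varphi-\Delta\varphi+V'(\varphi)=0,\qquad \varphi:\R\times\Sigma\to\R .
\end{equation}
The basic example is the $\varphi^p$--theory $(\Box+m^2)\varphi+\lambda\varphi^p=0$ with $\lambda\neq0$, for which $d=p+1$. We fix $s\ge1$ with $s>n/2$ and take the Cauchy data $(\varphi,\pi)=(\varphi,\partial_t\varphi)$ in $\mc E:=H^s(\Sigma)\times H^{s-1}(\Sigma)$. A \emph{first integral} on an open set $\Omega\subset\mc E$ is a function which is constant along every arc of solution contained in $\Omega$. Noether's theorem provides the energy and, for each $K$ in the Lie algebra $\mathfrak g$ of Killing fields, a momentum:
$$
H:=\int_\Sigma\Bigl(\frac{\pi^2+|\nabla\varphi|^2}{2}+V(\varphi)\Bigr),\qquad P_K:=\int_\Sigma\pi\,K\varphi .
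$$
We write $P=(P_1,\dots,P_D)$ for the momenta of a basis $K_1,\dots,K_D$ of $\mathfrak g$. The case $D=0$ is allowed.

The linear equation $(\Box+m^2)\varphi=0$ has many more conserved quantities. Each of its solutions $\psi$ defines one, namely $\mc I_\psi=\int_\Sigma(\varphi\,\partial_t\psi-\psi\,\partial_t\varphi)$. When $\psi$ is the product of $e^{\ii\omega t}$ and an eigenfunction, $|\mc I_\psi|^2$ is a first integral, the occupation number of the mode. Following a proposal of H\'elein \cite{He1}, Harrivel \cite{Ha} showed for $\Sigma=\R^n$ that $\mc I_\psi$ can be deformed into a conserved quantity of the interacting field, given by a series over planar binary trees; see \cite{HH,He2} for extensions. These series depend explicitly on time, and their convergence is established on bounded time intervals. Does the interacting field keep any true first integral besides those of Noether? We prove that on a compact space it does not.

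Call the pair $(\Sigma,d)$ \emph{exceptional} if $\Sigma$ is a round sphere and $(n,d)$ is one of $(2,6)$, $(3,4)$, $(5,3)$.

\begin{theorem*}
Assume that $(\Sigma,d)$ is not exceptional.
\begin{enumerate}
\item[(i)] Let $\Omega\subset\mc E$ be a connected open set which contains the orbit of a nonconstant periodic solution independent of the space variable. Every real analytic first integral $F$ on $\Omega$ satisfies
$$
\dd F\wedge\dd H\wedge\dd P_1\wedge\dots\wedge\dd P_D=0 .
$$
Hence $F$ is locally an analytic function of $H$ and $P$ on the dense open set where their differentials are independent.
\item[(ii)] Suppose that $V(0)=0$ is a strict local minimum of $V$. Then every real analytic first integral defined near $0\in\mc E$ is a convergent power series in $H,P_1,\dots,P_D$.
\end{enumerate}
For each exceptional pair there is a potential for which both conclusions fail.
\end{theorem*}

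If $\Sigma$ has no Killing field, the energy is therefore the only analytic first integral. On a flat torus one only has to add the linear momenta. The theorem also decides which perturbation series can converge.

\begin{coro}
Consider the $\varphi^p$--theory with $m>0$, $\lambda\ne0$ and $(\Sigma,p+1)$ not exceptional. If a series of homogeneous polynomials $F_2+F_3+\cdots$ converges near $0$ to a first integral, then $F_2$ is a linear combination of the free energy and the momenta. In particular no occupation number has a convergent deformation. No analytic change of variables fixing $0$ turns \eqref{E} into an equation which conserves the free energy of one eigenspace.
\end{coro}

Indeed the first assertion follows from (ii). The other two follow because a nonzero combination of the free energy and the momenta is a quadratic form of infinite rank.

The earlier results that we know of concern restricted classes of functionals. Kijowski \cite{Ki} and Goldschmidt and Sternberg \cite{GS} observed that the local observables $\mc I_\psi$ disappear in the presence of an interaction. For $n=1$, Zhiber and Shabat \cite{ZS} classified the equations which have local symmetries of higher order. Zakharov and Schulman \cite{ZSc} studied invariants with a quadratic leading part and related them to the vanishing of scattering amplitudes on resonant manifolds. Here the first integral may be nonlocal, may start at any order, and may lose any finite number of derivatives, since $s$ is arbitrary. We know of no earlier classification of this kind for a nonlinear wave equation.

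The hypotheses play a real role. On $\R^3$ the $\varphi^4$ model is completely integrable by scattering theory \cite{BZ}. On the circle the sine-Gordon equation has infinitely many analytic first integrals, whereas by our theorem its nonlinear Taylor truncations have no new one. So the obstruction cannot be read from a finite jet of $V$. In the same direction, on the circle and on spheres Birkhoff normal forms give, for almost every mass, quantities which are almost conserved to any finite order \cite{BDGS,BG}. By the corollary, the transformations cannot converge to an analytic one which makes them exactly conserved. We leave open the case of the non-conformal potentials for the three exceptional pairs.

One motivation comes from multisymplectic geometry, where one looks for observables which can be carried from one space-like slice to another, in order to compute their Poisson brackets \cite{He1}. The theorem shows that on a compact slice the explicit dependence on time in the construction of \cite{Ha} cannot be removed.

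We expand a first integral along a family of periodic orbits and study its lowest order term. This method goes back to Poincar\'e \cite{Po} and Ziglin \cite{Zi}; see \cite{MRS} for the use of higher variational equations. Our resonances involve one fixed mode and two modes of very high frequency. Their amplitudes are exponentially small, and we compute them by the complex WKB method, which Grigis \cite{Gr} and Ramond \cite{Ra} applied to the gaps of Hill's equation. The resonances force the Hessian of the first integral to act at high frequency like a derivation. A trace identity then shows that this derivation is a Killing field.

Section \ref{s1} sets up the perturbative calculus. Section \ref{s2} studies Hill's equation in complex time and ends with the local form of the theorem. The proof is in Section \ref{s3}. The computation of the amplitudes and the conformal examples are in the appendices.

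\section{Perturbative Calculus near a Homogeneous Solution}\label{s1}

\subsection{Function space background}
The volume of $\Sigma$ is normalized to $1$. A \emph{frequency} is a number $\nu>0$ such that $\nu^2$ is an eigenvalue of $-\Delta$. We denote by $\mc H_\nu$ the eigenspace and by $\Pi_\nu$ its projector. Let $\mc E_0\subset\mc E$ be the space of data with zero mean. An element of $\mc E_0$ is written $w=\sum w_\nu$ with $w_\nu=(w_\nu^1,w_\nu^2)\in\mc H_\nu\otimes\R^2$. For a finite set $S$ of frequencies we put $\mc F_S:=\bigoplus_{\nu\in S}\mc H_\nu\otimes\R^2$. The same letters denote the complexified spaces, and all pairings are extended bilinearly. The symplectic form is $\sigma(a,b):=\int_\Sigma(a^1b^2-a^2b^1)$, so that
\begin{equation}\label{dP}
\dd P_K(w)b=\sigma(Kw,b).
\end{equation}
A function is real analytic if it is locally the restriction of a bounded holomorphic function on the complexified space. Since $H^s$ is an algebra, \eqref{E} is locally well posed in $\mc E$, and smooth data give smooth solutions which depend smoothly on parameters.

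\subsection{A simple case: the linearized equation}
The homogeneous solutions satisfy $\ddot q+V'(q)=0$. The periodic orbit of the theorem, of energy $E_0$, belongs to a family $q=q_E$ indexed by the energy. The solution $q_E$ oscillates between two simple roots $x_-(E)<x_+(E)$ of $V=E$. We normalize it by $q(0)=x_+$ and call $T=T(E)$ its period. We are free to move $E_0$ slightly, so we assume that it is not a critical value of $V:\C\to\C$. Put
$$
U(t):=V''(q(t)),\qquad W(t):=V'''(q(t)),\qquad I:=\frac12\int_0^TU\,\dd t .
$$
The equation linearized at $q$ is $\ddot v-\Delta v+Uv=0$. On $\mc H_\nu$ it reduces to Hill's equation
\begin{equation}\label{hill}\tag{$H_\nu$}
\ddot y+(\nu^2+U(t))y=0 .
\end{equation}
We identify the solutions of these linear equations with their Cauchy data at $t=0$. Let $M_\nu\in SL_2$ be the monodromy $y\mapsto y(\cdot+T)$, and let $M$ act by $M_\nu$ on each $\mc H_\nu\otimes\C^2$. It preserves $\sigma$. The functions $T$, $I$ and $M_\nu$ are holomorphic in $E$ on a fixed neighbourhood of $E_0$.

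\subsection{First correction: position of the problem}
For $(E,w)$ close to $(E_0,0)$ in $\R\times\mc E_0$ there is a unique constant $x(E,w)$ close to $x_+(E_0)$ such that $(x(E,w),0)+w$ has energy $E$. It is analytic, and $x(E,w)=x_+(E)+O(\|w\|^2)$. These points form the hypersurface $\int_\Sigma\pi=0$, which is transverse to the orbits. Given a first integral $F$ as in (i), we expand
$$
f(E,w):=F\bigl((x(E,w),0)+w\bigr)=\sum_{r\ge0}f_r(E,w).
$$
Here $f_r$ is a continuous homogeneous polynomial of degree $r$ in $w$, holomorphic in $E$. We usually omit $E$.

Fix $r\ge1$. Let $X(w)=\sum X_\nu(w)$ be the Hamiltonian vector field of $f_r$, defined by $\dd f_r(w)b=\sigma(X(w),b)$. A priori it is a pair of distributions. For three solutions of the linearized equation put
$$
C(a,b,b'):=\int_0^TW(t)\int_\Sigma a\,b\,b'\ \dd t .
$$

\begin{lemma}\label{cohom}
Suppose that $f_0+\dots+f_{r-1}$ is a function of $E$ and $P(w)$. Then for real $E$ and every $w$ with finitely many components,
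\begin{gather}
f_r(Mw)=f_r(w),\qquad X(Mw)=MX(w),\label{inv}\\
f_{r+1}(Mw)-f_{r+1}(w)=\tfrac12C(w,w,X(w)).\label{coh}
\end{gather}
\end{lemma}

\begin{proof}
Consider the solution issued from the point $(E,\varepsilon w)$ of the hypersurface. Its mean is $q+O(\varepsilon^2)$, so it comes back to the hypersurface at a time $T+O(\varepsilon^2)$. Its part of zero mean is $\varepsilon v_1+\varepsilon^2v_2+O(\varepsilon^3)$. Here $v_1$ is the linearized solution with data $w$, and $v_2$ has zero data and solves
$$
\ddot v_2-\Delta v_2+Uv_2=-\tfrac12W\Bigl(v_1^2-\int_\Sigma v_1^2\Bigr).
$$
So the return map is $\varepsilon w\mapsto\varepsilon Mw+\varepsilon^2MQ+O(\varepsilon^3)$, where $MQ$ denotes the data of $v_2$ at time $T$. If $b$ is a linearized solution of zero mean, then $\frac{\dd}{\dd t}\sigma(v_2,b)=\frac12W\int_\Sigma v_1^2b$. Hence $\sigma(Q,b)=\frac12C(w,w,b)$.

The return map preserves $f$, $E$ and $P$, so it preserves $f_r+f_{r+1}+\cdots$. The terms of order $\varepsilon^r$ give \eqref{inv}. Those of order $\varepsilon^{r+1}$ give $f_{r+1}(Mw)-f_{r+1}(w)=-\dd f_r(w)Q=\sigma(Q,X(w))$, which is \eqref{coh}.
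\end{proof}

The problem is to show that \eqref{inv} and \eqref{coh} force $f_r$ to be a function of $E$ and $P$ as well.

\section{Hill's Equation in Complex Time}\label{s2}

We shall use the constants
$$
\beta:=\frac2{d-2},\qquad \mu:=1+\beta,\qquad \gamma:=\mu(\mu+1),\qquad c:=\frac{1}{2\mu-1}=\frac{d-2}{d+2}.
$$
Note that $0<c<1$, and that $nc=1$ exactly when $(n,d)$ is $(2,6)$, $(3,4)$ or $(5,3)$.

\subsection{The singularities}
The curve $\dot x^2=2(E-V(x))$, completed by its points at infinity, is a compact Riemann surface. The form $\dd t=\dd x/\dot x$ is holomorphic on it and has no zero on the affine part. For real $E$ the real orbit is a closed geodesic of the flat metric $|\dd t|$. When we translate it in imaginary time it sweeps out a cylinder. The area being finite, this cylinder meets the points at infinity at some finite height $\rho$ (see \cite[\S9]{St}). Thus $q$ is holomorphic and $T$--periodic on $0\le\im t\le\rho$, except at points $t_1,\dots,t_N$ modulo $T$, with $N\ge1$. They lie on the line $\im t=\rho$ and we number them from left to right.

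Each $t_j$ is an integral of $\dd x/\dot x$ along a path which ends at infinity, so it continues holomorphically in $E$. Put $z=t-t_j$. Inverting the integral near infinity gives $q=z^{-\beta}h_j(z^\beta)$, where $h_j$ is holomorphic, depends holomorphically on $E$, and $h_j(0)\ne0$. We cut the plane along the vertical half-line above each $t_j$. For complex $E$ near $E_0$, the solution $q$ is then holomorphic on a neighbourhood of any bounded part of the closed strip, minus the cuts. The number $N$ is upper semicontinuous in real $E$. We move $E_0$ so that $N$ is locally minimal. Then $t_1,\dots,t_N$ have the same imaginary part for all real $E$ near $E_0$.

Since $\dot q$ solves $(H_0)$ and behaves like $z^{-\mu}$, we have
\begin{equation}\label{sing}
U=-\gamma z^{-2}(1+O(z^\beta)),\qquad W\dot q=\dot U=2\gamma z^{-3}(1+O(z^\beta)).
\end{equation}
In the variable $z^\beta$, equation \eqref{hill} has a regular singular point. Its solutions behave like $z^{-\mu}$ or $z^{\mu+1}$. Hence
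$$
\alpha_j(y):=\lim_{t\to t_j}y(t)/\dot q(t)
$$
is a nonzero linear form on the space of solutions, holomorphic in the parameters.

\begin{lemma}\label{infty}
As functions of $E$ near $E_0$, these objects have the following properties.
\begin{enumerate}
\item[(a)] $T$ is not constant, and $T$, $I$ are linearly independent.
\item[(b)] If $j\ne j'$ and $a\in\Z$, then $t_j-t_{j'}-aT$ is not constant.
\item[(c)] Let $\nu,\nu'>0$. If $\tr M_\nu\equiv\tr M_{\nu'}$ then $\nu=\nu'$. If $\tr M_\nu\equiv2\cos\tau T$ for a constant $\tau$, then $\tau^2=c\nu^2$.
\item[(d)] For each $\nu>0$ the forms $\alpha_1$ and $\alpha_1\circ M_\nu$ are independent, except for isolated values of $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
We let $E$ tend to infinity along a non-real half-line issued from $E_0$ which contains no critical value of $V$. All paths on the curve are continued by isotopy. The real cycle becomes the closed lift of a path made of the segment $[x_-(E_0),x_+(E_0)]$ and of the two arcs described by $x_\pm$. For a polynomial $R$ this gives
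$$
\oint R(x)\,\dd t=\sqrt2\int_{E_0}^E\frac{[R(x_+)x_+'-R(x_-)x_-'](v)}{\sqrt{E-v}}\,\dd v+O(|E|^{-1/2}).
$$
The functions $x_\pm$ are distinct branches of $V^{-1}$, so $x_\pm(v)\sim c_\pm v^{1/d}$ with $c_+\neq c_-$. Put $h:=E^{1/d-1/2}$, which tends to $0$. Taking $R=1$ and $R=V''$, and writing $\mathrm B$ for Euler's Beta function, we find
$$
T\sim\tfrac{\sqrt2}{d}\,\mathrm B(\tfrac1d,\tfrac12)(c_+-c_-)\,h,\qquad
2I\sim\sqrt2(d-1)\,\mathrm B(1-\tfrac1d,\tfrac12)(c_+^{-1}-c_-^{-1})\,h^{-1}.
$$
This proves (a).

Now rescale $x$ by $E^{1/d}$ and $t$ by $h$. The energy becomes $1$, the potential becomes $\varepsilon^dV(x/\varepsilon)$ with $\varepsilon=E^{-1/d}$, and $\nu^2$ becomes $\kappa=\nu^2h^2$. The rescaled curves form a holomorphic family of smooth curves near $\varepsilon=0$, where the potential is a monomial. So the rescaled periods, the monodromy and the form $\alpha_1$ are holomorphic in $(\varepsilon,\kappa)$ near $(0,0)$. In particular $t_j-t_{j'}-aT=O(h)$. If this function were constant it would vanish, and (b) follows.

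We next compute at $\kappa=0$, for an arbitrary potential. The solutions $\dot q$ and $\partial_Eq$ have Wronskian $1$, and
$$
M\dot q=\dot q,\qquad M\partial_Eq=\partial_Eq-T'(E)\,\dot q .
$$
Hence $\tr M=2$, and $\alpha_1\wedge(\alpha_1\circ M)$ takes the value $-T'(E)$ on this basis. The solution with data $(0,1)$ at time $t$ equals $-T'(E)\dot q(t)^2$ at time $t+T$, so variation of constants gives $\partial_\kappa\tr M=T'(E)\oint\dot q^2\dd t$.

For a monomial at energy $1$, homogeneity gives $T'=(\frac1d-\frac12)T$. Since $\oint\dot q^2\dd t$ has derivative $T$, it also gives $\oint\dot q^2\dd t=T/(\frac1d+\frac12)$. The limit of the rescaled period is not zero, by the proof of (a). This proves (d). It also shows that, in the original variables,
$$
\tr M_\nu=2-c\nu^2T^2(1+o(1)),\qquad T\to0,
$$
which implies (c).
\end{proof}

Let $S'$ be a finite set of frequencies. By Lemma \ref{infty} we can take $T$ as the parameter, in place of $E$, on a small disc $\DD$ centred on the real axis. We can choose $\DD$ so that the following holds on a neighbourhood of its closure.
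\begin{enumerate}
\item[(D1)] For $j\neq j'$, $t_j-t_{j'}$ is real for real $T$, and $\frac{\dd}{\dd T}(t_j-t_{j'})\notin\Z$.
\item[(D2)] For $\nu\in S'$ the eigenvalues of $M_\nu$ are holomorphic. They are either everywhere distinct or both equal to a constant $\pm1$. The eigenspaces are holomorphic lines, on which $\alpha_1$ is not zero.
\item[(D3)] The numbers $\tr M_\nu$, $\nu\in S'$, are everywhere pairwise distinct.
\end{enumerate}
We then say that $\DD$ is \emph{adapted} to $S'$. We fix such a disc until the end of this section.

\subsection{High frequencies}
A quantity which depends on a large frequency $k$ is called \emph{negligible} if it is $O(k^{-A})$ for every $A$. The equation $p^2=k^2+U+p^{1/2}\partial_t^2(p^{-1/2})$ has a formal solution $p=k+U/(2k)+O(k^{-3})$, whose coefficients are real polynomials in $U$ and its derivatives. Let $p_k$ be its truncation at an order which tends slowly enough to infinity with $k$. The WKB functions $p_k^{-1/2}\exp(\pm\ii\int p_k)$ solve $(H_k)$ up to a negligible change of $U$, locally uniformly away from the singularities (see \cite{Ol}). Their Cauchy data at time $t$ are proportional to the $T$--periodic vectors
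$$
v_k^\pm(t):=\bigl(1,\ \pm\ii p_k(t)-\dot p_k(t)/2p_k(t)\bigr).
$$
We write $v_k^\pm$ for $v_k^\pm(0)$, and we put
$$
\Theta_k:=\int_0^Tp_k\,\dd t=kT+I/k+O(k^{-3}).
$$
By Gronwall's lemma on the segment $[0,T]$, the matrix of $M_k$ in the basis $v_k^\pm$ is $\mathrm{diag}(e^{\ii\Theta_k},e^{-\ii\Theta_k})$, up to a negligible multiple of $e^{k|\im T|}$. This holds uniformly on $\DD$. Let
$$
\DD_k:=\{T\in\DD\ ;\ \mathrm{dist}(kT,\pi\Z)>k^{-1/2}\}.
$$
On $\DD_k$ the difference of the two diagonal entries is at least of order $k^{-1/2}e^{k|\im T|}$. Since $\det M_k=1$, the matrix $M_k$ has holomorphic eigenvalues $\Lambda_k^{\pm1}$ and eigenvectors $y_k^\pm$ there, with
\begin{equation}\label{floq}
\Lambda_ke^{-\ii\Theta_k}-1\quad\text{and}\quad y_k^\pm-v_k^\pm\quad\text{negligible on }\DD_k.
\end{equation}
We write $y_k$ for $y_k^+$. For large $k$ and $l$ the set $\DD_k\cap\DD_l$ is connected, being $\DD$ minus small discs centred on the real axis.

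\begin{lemma}\label{nonres}
Let $\DD'$ be a closed disc in $\DD\cap\{\im T>0\}$, let $\vartheta$ be a holomorphic function without zeros on $\DD$, and let $R>0$. For $k$ large, $|l-k|\le R$ and every $\nu>0$:
\begin{enumerate}
\item[(a)] if $\vartheta\Lambda_k$ is an eigenvalue of $M_\nu$ throughout $\DD'$, then $\nu=k$ and $\vartheta\equiv1$;
\item[(b)] $\vartheta\Lambda_k\Lambda_l$ is not an eigenvalue of $M_\nu$ throughout $\DD'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the hypothesis of (a) holds along a sequence $k\to\infty$. On $\DD'$ the modulus of $\vartheta\Lambda_k$ is comparable to $e^{-k\im T}$. Hence $\nu\to\infty$, the eigenvalue is $\Lambda_\nu$, and $\nu-k$ is bounded. After extraction $\nu-k\to\tau$, and a fixed branch of the logarithm satisfies
$$
-\ii\log\vartheta=(\nu-k)T+(\nu^{-1}-k^{-1})I+O(k^{-3}).
$$
In the limit the left side equals $\tau T$. As $T$ and $I$ are independent, we deduce $\nu^{-1}-k^{-1}=O(k^{-3})$. So $\tau=0$ and $\vartheta\equiv1$. Then $\tr M_\nu\equiv\tr M_k$, and $\nu=k$ by Lemma \ref{infty}(c).

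In case (b) the same argument shows that $\nu-k-l$ is bounded and that $\nu^{-1}-k^{-1}-l^{-1}=O(k^{-3})$. This is impossible.
\end{proof}

\subsection{Resonances and their amplitudes}
For $T\in\DD_k\cap\DD_l$ and a solution $y$ of \eqref{hill} we define the \emph{amplitude}
$$
G_\nu(y):=\int_0^TW\,y\,y_k\,y_l\ \dd t .
$$
Fix $\nu\in S'$, an eigenvalue $\Lambda_\nu$ of $M_\nu$ and a holomorphic eigenvector $y_\nu$. Let $\tau\in\R$ satisfy $\tau^2\ne c\nu^2$. By Lemma \ref{infty}(c) there is a compact interval $J\subset\DD\cap\R$, not reduced to a point, on which $\tr M_\nu\ne2\cos\tau T$. That is, $\Lambda_\nu\ne e^{\pm\ii\tau T}$ on $J$. We consider a sequence of pairs $(k,l)$ with
$$
k\to\infty,\qquad l-k\to\tau .
$$
A \emph{resonance} is a value of $T$ at which $\Lambda_k\Lambda_l\Lambda_\nu=1$.

The solutions of $e^{\ii(k+l)T}\Lambda_\nu(T)=1$ near $J$ are at distance $O(1/k)$ from the real axis. Consecutive ones differ by $2\pi/(k+l)+O(k^{-2})$. At these points $e^{2\ii kT}=\Lambda_\nu^{-1}e^{-\ii\tau T}+o(1)$ and $e^{2\ii lT}=\Lambda_\nu^{-1}e^{\ii\tau T}+o(1)$, so
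\begin{equation}\label{gap}
e^{2\ii kT}\ \text{ and }\ e^{2\ii lT}\ \text{ stay away from }1 .
\end{equation}
Therefore, for some $\delta>0$, the discs of radius $2\delta/k$ around these points lie in $\DD_k\cap\DD_l$. By \eqref{floq} and Rouch\'e's theorem each disc contains exactly one resonance, at distance $O(k^{-2})$ from its centre. These are the resonances that we use.

\begin{lemma}\label{ampl}
At these resonances we have, uniformly and with a factor $C_*\neq0$,
$$
G_\nu(y_\nu)=C_*\Bigl(\sum_{j=1}^N\alpha_j(y_\nu)\,e^{\ii(k+l)(t_j-t_1)}+o(1)\Bigr).
$$
\end{lemma}

The proof is given in Appendix \ref{appA}. The factor $C_*$ depends on $k,l,T$ and is exponentially small. We only need to know that it is not zero. A resonance will be called \emph{active} if $G_\nu(y_\nu)\ne0$.

\begin{prop}\label{active}
For large $k$, among any $N$ consecutive resonances near $J$ at least one is active. In particular every point of $J$ is at distance $O(1/k)$ from an active resonance.
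\end{prop}

\begin{proof}
Otherwise we find, along a subsequence, $N$ consecutive inactive resonances which tend to a point $T_\infty\in J$. By (D1) the exponentials in Lemma \ref{ampl} are bounded. From one resonance to the next, the $j$-th exponential is multiplied by $\xi_j+o(1)$, where
$$
\xi_j:=\exp\Bigl(2\pi\ii\,\frac{\dd(t_j-t_1)}{\dd T}(T_\infty)\Bigr).
$$
After a further extraction we obtain $\sum_ja_j\xi_j^h=0$ for $h=0,\dots,N-1$, with $a_1=\alpha_1(y_\nu)$. The $\xi_j$ are distinct by (D1) and $a_1\neq0$ by (D2). This contradicts the invertibility of the Vandermonde matrix.
\end{proof}

We can now state the local form of the main result.

\begin{theorem}\label{local}
If $(\Sigma,d)$ is not exceptional, there is an analytic function $\Phi$ near $(E_0,0)\in\R\times\R^D$ such that $f(E,w)=\Phi(E,P(w))$.
\end{theorem}

\section{Proof of the main theorem}\label{s3}

We show by induction that each $f_r$ is a polynomial in $P(w)$ with coefficients holomorphic in $E$. This is clear for $r=0$. Let $r\geq1$ and assume it for the lower degrees, so that Lemma \ref{cohom} applies. We fix a finite set $S$ of frequencies.

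\subsection{Algebraic calculations}
The identities \eqref{inv} extend to complex $E$ by analyticity.

\begin{lemma}\label{finite}
There is a finite set $S'\supset S$ such that $X(\mc F_S)\subset\mc F_{S'}$ for all $E$.
\end{lemma}

\begin{proof}
We work on a disc where the eigenvalues of $M$ on $\mc F_S$ are holomorphic. Suppose that $X_\nu$ does not vanish identically on $\mc F_S$. By \eqref{inv}, for an open set of parameters it is a nonzero fixed vector of the operator $Y\mapsto M_\nu^{-1}Y\circ M$, acting on homogeneous polynomial maps of degree $r-1$. So $M_\nu$ has an eigenvalue equal to a product $\vartheta$ of $r-1$ eigenvalues of $M|_{\mc F_S}$. There are finitely many such products, so $\tr M_\nu\equiv\vartheta+\vartheta^{-1}$ for one of them. By Lemma \ref{infty}(c), each product corresponds to at most one $\nu$.
\end{proof}

The lemma holds for any finite set. So \eqref{coh} involves only finitely many modes when $w$ does, and it also extends to complex $E$. From now on $\DD$ is a disc adapted to $S'$.

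Let $k,l$ be large frequencies with $l-k$ bounded. Take $T\in\DD_k\cap\DD_l$, $\psi_k\in\mc H_k$ and $\psi_l\in\mc H_l$, and put $a=\psi_k\,y_k$ and $b=\psi_l\,y_l$.

\begin{lemma}\label{hess}
There is an endomorphism $A_k(w)$ of $\mc H_k$, polynomial in $w\in\mc F_S$ and holomorphic on $\DD_k$, such that
$$
\dd X(w)a=(A_k(w)\psi_k)\,y_k,\qquad A_k(Mw)=A_k(w),\qquad \dd^2X(w)[a,b]=0 .
$$
\end{lemma}

\begin{proof}
Differentiating \eqref{inv} gives, for every frequency $\nu$,
\begin{gather*}
\Lambda_k\,\dd X_\nu(Mw)a=M_\nu\,\dd X_\nu(w)a,\\
\Lambda_k\Lambda_l\,\dd^2X_\nu(Mw)[a,b]=M_\nu\,\dd^2X_\nu(w)[a,b].
\end{gather*}
We argue as in Lemma \ref{finite}, on a disc $\DD'$ in the upper half-plane. If $\dd X_\nu(w)a$ is not identically zero, then $\vartheta\Lambda_k$ is an eigenvalue of $M_\nu$ throughout $\DD'$, for some product $\vartheta$ of $r-2$ eigenvalues of $M|_{\mc F_S}$. By Lemma \ref{nonres}(a), $\nu=k$ and this eigenvalue is $\Lambda_k$. In particular there is no component along $y_k^-$. In the same way Lemma \ref{nonres}(b) shows that $\dd^2X_\nu(w)[a,b]=0$. These identities extend from $\DD'$ to the connected sets $\DD_k$ and $\DD_k\cap\DD_l$. The invariance of $A_k$ is the first relation above.
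\end{proof}

Put $\Lambda:=\Lambda_k\Lambda_l$ and $h(w):=\dd^2f_{r+1}(w)[a,b]$. We differentiate \eqref{coh} in the directions $a$ and $b$ at a point $w\in\mc F_S$. By Lemma \ref{hess} we get
$$
\Lambda h(Mw)-h(w)=\sum_{\nu\in S'}G_\nu(Z_\nu(w)),
$$
where $Z_\nu(w)\in\C^2$ is defined by
\begin{equation}\label{Z}
Z_\nu(w):=\int_\Sigma\Bigl(X_\nu(w)\,\psi_k\psi_l+w_\nu\,(A_k(w)\psi_k)\,\psi_l+w_\nu\,\psi_k\,(A_l(w)\psi_l)\Bigr).
\end{equation}
Since $Z_\nu(Mw)=M_\nu Z_\nu(w)$, this equation is solved by
\begin{equation}\label{sol}
h(w)=\sum_{\nu\in S'}G_\nu(\zeta_\nu),\qquad \zeta_\nu:=(\Lambda M_\nu-1)^{-1}Z_\nu(w).
\end{equation}
On $\DD'$ the factor $\Lambda$ is small, so the solution is unique there. Hence \eqref{sol} is an identity between meromorphic functions on $\DD_k\cap\DD_l$. Its left side is holomorphic.

\begin{lemma}\label{nopole}
The vector $\zeta_\nu$ is holomorphic at each active resonance of an eigenvalue $\Lambda_\nu$.
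\end{lemma}

\begin{proof}
By (D3) the other vectors $\zeta_{\nu'}$ are holomorphic at this point, hence so is $G_\nu(\zeta_\nu)$. If $\zeta_\nu$ had a pole, its leading Laurent coefficient would be in the kernel of $\Lambda M_\nu-1$. By (D2) it would be a nonzero multiple of $y_\nu$. As $G_\nu(y_\nu)\neq0$, the function $G_\nu(\zeta_\nu)$ would have a pole too.
\end{proof}

\subsection{Analytic study}
We now pass from the active resonances to all values of $T$.

\begin{lemma}\label{interp}
Let $g_k$ be holomorphic functions on $\DD$, bounded by a power of $k$. Suppose that they are uniformly negligible on a set which meets a disc of radius $O(1/k)$ around each point of $J$. Then they are negligible on compact subsets of $\DD$.
\end{lemma}

\begin{proof}
Say $|g_k|\le k^{A}$. Given $T\in J$ and an integer $m$, choose $m$ points of the set at distance $O_m(1/k)$ from $T$ and at mutual distances at least $1/k$. Lagrange interpolation at these points and Cauchy's formula for the remainder give $g_k(T)=O_m(k^{A-m})$. So $g_k$ is negligible on $J$. The two-constants theorem in $\DD\setminus J$ concludes.
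\end{proof}

\begin{prop}\label{comm}
Let $T\in\DD$ and $w\in\mc F_S$ be real. There is an operator $B$, defined on finite sums of eigenfunctions and preserving each eigenspace, with the following property. For $\nu\in S$ and $i\in\{1,2\}$, the $L^2$ operator norm of
$$
\Pi_l\bigl([B,w^i_\nu]-X^i_\nu(w)\bigr)\Pi_k
$$
is negligible, uniformly for $l-k$ in a compact subset of $\R\setminus\{\pm\sqrt c\,\nu\}$. Here functions act by multiplication.
\end{prop}

\begin{proof}
We keep $w$ fixed and let $T$ vary in $\DD$. For large $k$ define $\tilde A_k\in\mathrm{End}(\mc H_k)$ by
$$
\sigma(v_k^+,v_k^-)\int_\Sigma(\tilde A_k\psi)\psi'=\dd^2f_r(w)[\psi\,v_k^+,\psi'\,v_k^-],\qquad\psi,\psi'\in\mc H_k .
$$
It is holomorphic on the whole of $\DD$. It is bounded by a power of $k$, because $f_r$ is continuous on $\mc E_0$. The same formula with $y_k^\pm$ in place of $v_k^\pm$ gives $A_k(w)$. So $\tilde A_k-A_k(w)$ is negligible on $\DD_k$, by \eqref{floq}. Let $\tilde Z_\nu$ be defined by \eqref{Z} with $\tilde A$ in place of $A$.

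Take any sequence $k\to\infty$, $l-k\to\tau$ with $\tau^2\neq c\nu^2$, and real $\psi_k,\psi_l$ of norm $1$. We claim that $\tilde Z_\nu$ is negligible on compact subsets of $\DD$. There are two cases in (D2).

Suppose first that the eigenvalues of $M_\nu$ are distinct. By Lemma \ref{nopole}, the coordinate of $Z_\nu$ along an eigenvector vanishes at the active resonances of the corresponding eigenvalue. The claim follows from Proposition \ref{active} and Lemma \ref{interp}.

Otherwise there is a holomorphic basis $y_\nu,y^*$ with $M_\nu y_\nu=\epsilon y_\nu$ and $M_\nu y^*=\epsilon y^*+y_\nu$, where $\epsilon=\pm1$. In this basis
$$
Z^{(2)}=(\epsilon\Lambda-1)\zeta^{(2)},\qquad Z^{(1)}=(\epsilon\Lambda-1)\zeta^{(1)}+\Lambda\zeta^{(2)}.
$$
As before, $\tilde Z^{(2)}$ is negligible. On the circle of radius $\delta/k$ around an active resonance, $|\epsilon\Lambda-1|$ is bounded below, so $\zeta^{(2)}$ is negligible there. By Lemma \ref{nopole} and the maximum principle it is negligible at the resonance. Then $Z^{(1)}$ is negligible at the active resonances, and Lemma \ref{interp} proves the claim.

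For real $T$ the vectors $v_k^\pm$ are conjugate, $\sigma(v_k^+,v_k^-)$ is purely imaginary, and $\dd^2f_r(w)$ is real and symmetric. So the matrix of $\tilde A_k$ in a real orthonormal basis is anti-Hermitian, and its real part $B_k$ is antisymmetric. Let $B$ act by $B_k$ on $\mc H_k$ for large $k$ and by $0$ on the other eigenspaces. Then
$$
\mathrm{Re}\,\tilde Z^i_\nu=\int_\Sigma\psi_l\,\bigl(X^i_\nu(w)-[B,w^i_\nu]\bigr)\psi_k .
$$
The sequence was arbitrary, so the estimate is uniform.
\end{proof}

\subsection{Geometric study}
Let $S\Sigma$ be the unit tangent bundle with its Liouville probability measure, $g_t$ the geodesic flow and $\mc G$ its generator. A function $u$ on $\Sigma$ is also regarded as a function on $S\Sigma$, and we put
$$
Lu(x,\xi):=(\mc G^2u-c\Delta u)(x,\xi)=\Hess_xu(\xi,\xi)-c\Delta u(x).
$$
On $\mc H_\nu$ we have $L=\mc G^2+c\nu^2$. So $L$ removes exactly the two frequencies $\pm\sqrt c\,\nu$ which are missing in Proposition \ref{comm}.

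Let $Y$ be a tangent vector to $S\Sigma$ at $(x,\xi)$, with projection $Y_h\in T_x\Sigma$. The number $Y(Lu)$ depends only on the $3$--jet of $u$ at $x$. In normal coordinates $\mathsf x$ centred at $x$, the function $u=(\eta\cdot\mathsf x)^3/6$ gives
\begin{equation}\label{cubic}
Y(Lu)=(\eta\cdot Y_h)\,\bigl((\eta\cdot\xi)^2-c|\eta|^2\bigr).
\end{equation}

\begin{deff}
A finite family $(u_j)$ of real smooth functions is \emph{rich} if its $3$--jets span the space of $3$--jets at every point of $\Sigma$, and the map $\iota:=(Lu_j,\mc GLu_j)_j$ is injective on $S\Sigma$.
\end{deff}

The condition on jets implies that $(Lu_j)_j$ is an immersion. Indeed, if $Y(Lu)=0$ for all $u$, then $Y_h=0$ by \eqref{cubic}, and quadratic functions $u$ then show that $Y=0$. Thus $\iota$ is an embedding for a rich family, and richness is an open condition. A family which contains a rich one is rich.

\begin{lemma}\label{rich}
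There is a finite set $S_0$ of frequencies and a rich family $(u_\nu)_{\nu\in S_0}$ with $u_\nu\in\mc H_\nu$.
\end{lemma}

\begin{proof}
We use a dimension count in the manner of Whitney. Let $\ell_b$ be a family of real distributions, depending smoothly on a point $b$ of a manifold $\mc B$, none of which is a smooth function. Each $\ell_b$ is then nonzero on infinitely many eigenspaces. For a set $\mc S$ of $\dim\mc B+1$ frequencies, let $\mc B_{\mc S}$ be the open set where $\ell_b$ is nonzero on every $\mc H_\nu$, $\nu\in\mc S$. The equations $\ell_b(u_\nu)=0$, $\nu\in\mc S$, define a submanifold of $\mc B_{\mc S}\times\prod_{\mc S}\mc H_\nu$ of codimension larger than $\dim\mc B$. Its projection to $\prod_{\mc S}\mc H_\nu$ has measure zero. Countably many sets $\mc B_{\mc S}$ cover $\mc B$. So, for a product Gaussian measure, almost every sequence $(u_\nu)$ is annihilated by none of the $\ell_b$.

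We apply this to the nonzero linear forms on $3$--jets at the points of $\Sigma$, and to the forms $u\mapsto Lu(x,\xi)-Lu(x',\xi')$ with $x\ne x'$. We obtain a sequence whose $3$--jets span everywhere and for which the $Lu_\nu$ separate points of different fibres. Inside one fibre, the $Lu_\nu$ determine $\xi$ up to sign. The $\mc GLu_\nu$ are odd in $\xi$ and do not all vanish, so they determine the sign.

By compactness finitely many $u_\nu$ suffice for the condition on jets. They give an immersion, which separates close points. Finitely many more separate the remaining compact set of pairs.
\end{proof}

\begin{prop}\label{killing}
Assume that $(\Sigma,d)$ is not exceptional. Let $u_j,u'_j\in\mc H_{\nu_j}$ be real, with $(u_j)$ rich. Suppose that there is an operator $B$ preserving each eigenspace such that $\Pi_l([B,u_j]-u'_j)\Pi_k$ is negligible, uniformly for $l-k$ in compact subsets of $\R\setminus\{\pm\sqrt c\,\nu_j\}$. Then there is a Killing field $K$ such that $u'_j=Ku_j$ for all $j$.
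\end{prop}

\begin{proof}
\emph{Step 1: a trace identity.} For $\chi\in C_c^\infty(\R)$ write $\chi(\tau)=\int\check\chi(t)e^{\ii t\tau}\dd t$. To a smooth function $u$ we attach the bounded operator
$$
\mathrm{Op}_\chi(u):=\int\check\chi(t)\,e^{\ii t\sqrt{-\Delta}}\,u\,e^{-\ii t\sqrt{-\Delta}}\,\dd t=\sum_{k,l\ge0}\chi(l-k)\,\Pi_l\,u\,\Pi_k
$$
and the function $u^\chi:=\int\check\chi(t)\,u\circ g_t\,\dd t$ on $S\Sigma$. The operator $\mathrm{Op}_\chi(u)$ preserves finite sums of eigenfunctions.

We use two classical results \cite[Ch.~25 and 29]{Ho}. By Egorov's theorem, $e^{\ii t\sqrt{-\Delta}}ue^{-\ii t\sqrt{-\Delta}}$ is a pseudodifferential operator of order $0$ with principal symbol $u\circ g_t$. By the local Weyl law, for such an operator $O$ the ratio $\tr(\Pi_{\le R}O)/\tr\Pi_{\le R}$ tends, as $R\to\infty$, to the integral of the principal symbol over $S\Sigma$. Here $\Pi_{\le R}=\sum_{0\le k\le R}\Pi_k$. By dominated convergence, the same ratio for a product of operators $\mathrm{Op}_\chi(u)$ tends to the integral of the product of the functions $u^\chi$. For a compact operator it tends to $0$.

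Choose indices $j_1,\dots,j_m$ and functions $\chi_a\in C_c^\infty(\R\setminus\{\pm\sqrt c\,\nu_{j_a}\})$. The number of frequencies below $k$ grows polynomially. So the hypothesis implies that $[B,\mathrm{Op}_{\chi_a}(u_{j_a})]-\mathrm{Op}_{\chi_a}(u'_{j_a})$ is compact. On the other hand $B$ commutes with $\Pi_{\le R}$, so that
$$
\tr\Bigl(\Pi_{\le R}\Bigl[B,\prod_a\mathrm{Op}_{\chi_a}(u_{j_a})\Bigr]\Bigr)=0 .
$$
We expand the commutator by the Leibniz rule and let $R\to\infty$. This gives
\begin{equation}\label{law}
\sum_{a=1}^m\int_{S\Sigma}(u'_{j_a})^{\chi_a}\prod_{a'\ne a}(u_{j_{a'}})^{\chi_{a'}}=0 .
\end{equation}

\emph{Step 2: a vector field on $S\Sigma$.} Identity \eqref{law} remains true for $\chi_a=(c\nu_{j_a}^2-\tau^2)\chi$ with any $\chi\in C_c^\infty(\R)$. Indeed, cutting this function off at distance $\varepsilon$ from the two zeros changes $\check\chi_a$ by $O(\varepsilon)$ in $L^1$. With this choice $u^{\chi_a}=(Lu)^\chi$ for $u\in\mc H_{\nu_{j_a}}$. In each factor we now let $\check\chi$ tend to the Dirac mass or to its derivative. Putting $\iota':=(Lu'_j,\mc GLu'_j)_j$, we obtain
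$$
\int_{S\Sigma}\dd\Psi(\iota)\,\iota'=0
$$
for every polynomial $\Psi$, and by density for every smooth $\Psi$.

Since $\iota$ is an embedding, we can choose $\Psi$ vanishing on $\iota(S\Sigma)$, with gradient there equal to the normal part of $\iota'$. So this normal part is zero. Hence there is a smooth vector field $Y$ on $S\Sigma$ with
$$
Y(Lu_j)=Lu'_j,\qquad Y(\mc GLu_j)=\mc GLu'_j .
$$
Thus $[Y,\mc G]Lu_j=0$ for all $j$, and $[Y,\mc G]=0$ because $(Lu_j)_j$ is an immersion.

\emph{Step 3: $Y$ comes from an isometry.} Fix $x\in\Sigma$ and $\eta\neq0$. Some linear combination of the $u_j$ has the same $3$--jet at $x$ as $(\eta\cdot\mathsf x)^3/6$. By \eqref{cubic}, for $|\xi|=1$,
$$
(\eta\cdot Y_h(x,\xi))\,\bigl((\eta\cdot\xi)^2-c|\eta|^2|\xi|^2\bigr)=Q_\eta(\xi).
$$
The right side is obtained by applying $L$ to the same combination of the $u'_j$, so it is a quadratic form in $\xi$. If $n\ge2$, the second factor on the left is a nondegenerate indefinite form, because $0<c<1$. The form $Q_\eta$ vanishes on its null cone, hence is a constant multiple of it. So $Y_h(x,\xi)$ does not depend on $\xi$. If $n=1$ the same conclusion holds because $Q_\eta$ is even.

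Therefore $Y$ projects to a vector field $K$ on $\Sigma$. As $Y$ commutes with $\mc G$, the flow of $K$ sends unit speed geodesics to unit speed geodesics, and its differential on $S\Sigma$ is the flow of $Y$. So $K$ is a Killing field and $Y(Lu)=L(Ku)$.

It follows that $u:=u'_j-Ku_j\in\mc H_{\nu_j}$ satisfies $Lu=0$. This means that $\Hess u$ equals $-c\nu_j^2u$ times the metric. If $u\neq0$, taking the trace gives $nc=1$, hence $n\geq2$. Obata's theorem \cite{Ob} states that a closed connected manifold of dimension at least $2$ which carries such a function is a round sphere. The pair $(\Sigma,d)$ would then be exceptional. So $u=0$.
\end{proof}

\subsection{Summation of the series}
\begin{proof}[Proof of Theorem \ref{local}]
Take $S\supset S_0$. By Lemma \ref{rich} there is a nonempty open set of real $w\in\mc F_S$ for which the family $(w_\nu^i)$ is rich. Let $T\in\DD$ be real. For such $w$, Propositions \ref{comm} and \ref{killing} give a Killing field $K$ with $X_\nu(w)=Kw_\nu$ for all $\nu\in S$. By \eqref{dP} and analytic continuation,
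\begin{equation}\label{wedge}
\dd f_r\wedge\dd P_1\wedge\dots\wedge\dd P_D=0
\end{equation}
on the complex space $\mc F_S$, for all $E$ in the original neighbourhood of $E_0$.

Let $u_0:=\sum_{\nu\in S_0}u_\nu$, with the family of Lemma \ref{rich}. If $Ku_0=0$ then $Ku_\nu=0$ for each $\nu$, so $K=0$. Hence $K_1u_0,\dots,K_Du_0$ are independent. The set $\mc U$ of those $u\in\bigoplus_{\nu\in S}\mc H_\nu$ which share this property is the complement of a proper complex algebraic subset, so it is connected. On $\{(u,\pi)\in\mc F_S\,;\,u\in\mc U\}$ the map $P$ is a submersion. Its fibres are affine bundles over $\mc U$, hence connected. By \eqref{wedge}, $f_r$ is constant on each of them.

Choose a real linear map $\varpi:\R^D\to\bigoplus_{\nu\in S_0}\mc H_\nu$ with $P(u_0,\varpi(\zeta))=\zeta$. For every $\varepsilon\neq0$ we obtain
\begin{equation}\label{section}
f_r(E,w)=f_r\bigl(E,(\varepsilon u_0,\ \varepsilon^{-1}\varpi(P(w)))\bigr).
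\end{equation}
This holds on every $\mc F_S$ with $S\supset S_0$, and by density on $\mc E_0$. The induction is complete.

Finally fix $\varepsilon$ small and sum \eqref{section} over $r$. The theorem follows, with $\Phi(E,\zeta):=f(E,(\varepsilon u_0,\varepsilon^{-1}\varpi(\zeta)))$.
\end{proof}

\begin{proof}[Proof of (i) and (ii)]
Every point close to $(x_+(E_0),0)$ reaches the hypersurface $\int_\Sigma\pi=0$ in a short time. So $F=\Phi(H,P)$ on an open subset of $\Omega$, and the identity of (i) holds on $\Omega$ by analytic continuation. Consider now a point $(\varepsilon u_0,\pi_0)$ where $\varepsilon\neq0$ and $\pi_0$ is a nonzero constant. There the partial gradients of $H,P_1,\dots,P_D$ with respect to $\pi$ are $\pi_0,\varepsilon K_1u_0,\dots,\varepsilon K_Du_0$, which are independent. By analyticity the differentials are independent on a dense open set. On that set the implicit function theorem gives the last assertion of (i).

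In case (ii), every ball around $0$ contains homogeneous periodic orbits. So the identity of (i) holds on a complex ball where $F$ is holomorphic. For small $\varepsilon>0$ we have $H(\varepsilon u_0,0)>0$. Consider the complex data
$$
\phi_\varepsilon:=\bigl(\varepsilon u_0,\ \ii\sqrt{2H(\varepsilon u_0,0)}\bigr).
$$
They tend to $0$ with $\varepsilon$, the functions $H$ and $P$ vanish at $\phi_\varepsilon$, and $(H,P)$ is a submersion at $\phi_\varepsilon$. Hence $F=\Phi(H,P)$ near one such point, with $\Phi$ holomorphic near $0\in\C^{1+D}$. Both sides are holomorphic near the whole arc $\varepsilon\mapsto\phi_\varepsilon$, including its end point $0$. So they agree near $0$.
\end{proof}

The last assertion of the theorem is proved in Appendix \ref{appB}.

\appendix
\section{Appendix: the resonant amplitudes}\label{appA}

We prove Lemma \ref{ampl}. At a resonance the function $Wy_\nu y_ky_l$ is $T$--periodic. We move the path of integration to the periodic broken line $\Gamma$ with vertices $t_j-\ii/k$. Let $m_0,\dots,m_N=m_0+T$ be the midpoints of its segments. Let $\Gamma_j$ be the part from $m_{j-1}$ to $m_j$, on which we put $z=t-t_j$.

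By (D1) and $\im T=O(1/k)$, the quantity $\im k(t-t_1)$ is bounded on $\Gamma_j$. Moreover $|z|$ is comparable to $1/k+|\mathrm{Re}\,z|$ there, so $k^{-1}\int_{\Gamma_j}|U|\,|\dd t|=O(1)$. Consequently the transfer matrices of $(H_k)$ and $(H_l)$ along $\Gamma_j$ are bounded in the norm $|y|+|\dot y|/k$. We put
$$
e_j:=e^{\ii k(t_j-t_1)},\qquad\tilde e_j:=e^{\ii l(t_j-t_1)},\qquad\alpha_j:=\alpha_j(y_\nu).
$$
We may multiply $y_k$ and $y_l$ by nonzero constants, since this only changes $C_*$. All the estimates below hold along any sequence of resonances, hence uniformly.

\subsection{The case $d\ge5$}
Here $1<\mu<2$. Write a solution of $(H_k)$ as
$$
y=ae^{\ii k(t-t_1)}+be^{-\ii k(t-t_1)},\qquad\dot y=\ii k\bigl(ae^{\ii k(t-t_1)}-be^{-\ii k(t-t_1)}\bigr).
$$
Then $|(\dot a,\dot b)|\le Ck^{-1}|U|\,|(a,b)|$. So $(a,b)$ has relative variation $O(1/R)$ on each part of $\Gamma_j$ where $|z|\ge R/k$. On the part $|z|\le R/k$ we use the variable $\mathsf s=kz$. By \eqref{sing} the equation converges to
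\begin{equation}\label{bessel}
Y''+(1+U_0)Y=0,\qquad U_0(\mathsf s):=-\gamma/\mathsf s^2,
\end{equation}
on the line $\im\mathsf s=-1$. The solutions of \eqref{bessel} are $\sqrt{\mathsf s}$ times Hankel functions of order $\mu+\frac12$. By their connection formulas \cite[Ch.~7]{Ol}, a solution asymptotic to $Ae^{\ii\mathsf s}+Be^{-\ii\mathsf s}$ at the left end of the line is asymptotic to $Ae^{\ii\mathsf s}+(B+\varsigma A)e^{-\ii\mathsf s}$ at the right end, where $|\varsigma|=2|\sin\pi\mu|\ne0$. We let $k\to\infty$ and then $R\to\infty$. This shows that crossing $\Gamma_j$ changes $(a,b)$ into $(a,b+\varsigma e_j^2a)+o(1)$.

Normalize $y_k$ by $|(a,b)|=1$ at $m_0$. Since $\Lambda_k=e^{\ii kT}(1+o(1))$, the Floquet condition gives, at $m_0$,
$$
(e^{2\ii kT}-1)\,b=\varsigma a\sum_je_j^2+o(1).
$$
By \eqref{gap}, $|a|$ is bounded below. So we may normalize instead by $a=1$ at $m_0$, and $b$ remains bounded. We do the same for $y_l$. After extraction, $y_k$ and $y_l$ converge near $t_j$ to solutions $Y$ and $\tilde Y$ of \eqref{bessel}. Their coefficients $A$ and $\tilde A$ are the limits of $e_j$ and $\tilde e_j$.

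By \eqref{sing}, $|Wy_\nu|\le C|z|^{-3}$ on $\Gamma_j$ and $k^{-3}(Wy_\nu)(t_j+\mathsf s/k)=\alpha_jU_0'(\mathsf s)+o(1)$. By dominated convergence,
$$
k^{-2}\int_{\Gamma_j}Wy_\nu y_ky_l\,\dd t=\alpha_j\int U_0'\,Y\tilde Y\,\dd\mathsf s+o(1).
$$
The integrand on the right is the derivative of $Y'\tilde Y'+(1+U_0)Y\tilde Y$. At the left end this expression tends to $2(A\tilde B+B\tilde A)$. At the right end it tends to the same value plus $4\varsigma A\tilde A$. Therefore
$$
G_\nu(y_\nu)=4\varsigma k^2\Bigl(\sum_j\alpha_je_j\tilde e_j+o(1)\Bigr).
$$

\subsection{The cases $d=3$ and $d=4$}
Now $\mu=3$ or $\mu=2$, so $\varsigma=0$ and we must go two orders further. The function $q$ is elliptic. After a translation of $x$ which removes the term of degree $d-1$ from $V$, the equation for $q$ shows that
$$
U=-\gamma z^{-2}+U_j+O(z),
$$
with a constant $U_j$. Equation \eqref{bessel} has the single-valued solutions $Y(\pm\mathsf s)$, where
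$$
Y(\mathsf s)=e^{\ii\mathsf s}\Bigl(1+\frac{3\ii}{\mathsf s}-\frac3{\mathsf s^2}\Bigr)\quad(\mu=2),\qquad
Y(\mathsf s)=e^{\ii\mathsf s}\Bigl(1+\frac{6\ii}{\mathsf s}-\frac{15}{\mathsf s^2}-\frac{15\ii}{\mathsf s^3}\Bigr)\quad(\mu=3).
$$
The constant term in the Laurent series of $Y^2$ is $1-12+30-24+6=1$ in the first case. It is $1-24+132-280+270-120+20=-1$ in the second. So it equals $(-1)^\mu$.

\emph{Step 1: the reflection is $O(k^{-3})$.} On the circle $|\mathsf s|=1$, equation $(H_k)$ reads
$$
Y''+\bigl(1+U_jk^{-2}-\gamma\mathsf s^{-2}+O(k^{-3})\bigr)Y=0 .
$$
Without the last term all its solutions are single-valued. So the monodromy around $t_j$ is $1+O(k^{-3})$. Hence the transfer matrices from $m_{j-1}$ to $m_j$ below and above $t_j$ differ by $O(k^{-3})$.

We deform the upper path into the broken line through $t_j+\ii\eta$, with $\eta>0$ small and fixed. Take the exact solution with data $v_k^+$ at this vertex. When we go down either side, $|e^{\ii kt}|$ increases. So by Gronwall's lemma this solution agrees with the WKB function up to a negligible relative error. It follows that continuation along $\Gamma_j$ sends $v_k^+(m_{j-1})$ to
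$$
e^{\ii k(m_j-m_{j-1})}(1+O(1/k))\,v_k^+(m_j)+O(k^{-3}).
$$
The monodromy along $\Gamma$ is bounded, and its eigenvalues stay apart by \eqref{gap}. Thus at each $m_j$ the data of $y_k$ are proportional to $v_k^+(m_j)$, with a relative error $O(k^{-3})$.

We normalize by $y_k(m_0)=e^{\ii k(m_0-t_1)}$, and likewise for $y_l$. Since $U+\gamma z^{-2}$ is bounded on $\Gamma_j$, variation of constants gives
\begin{equation}\label{approx}
y_k=e_jY(kz)+O(1/k),\qquad y_l=\tilde e_jY(lz)+O(1/k)\qquad\text{on }\Gamma_j .
\end{equation}

\emph{Step 2: an integration by parts.} Put
$$
u:=y_ky_l,\qquad\tilde u:=\dot y_ky_l-y_k\dot y_l,\qquad\kappa:=\frac{k^2+l^2}2,\qquad\varrho:=l^2-k^2 .
$$
The two Hill equations give
$$
\dot{\tilde u}=\varrho u,\qquad\dddot u+4(\kappa+U)\dot u+2\dot Uu+\varrho\tilde u=0 .
$$
Let $\omega^2:=\varrho^2/4\kappa$, which tends to $\tau^2$. Let $\theta(z):=\sin(\omega z)/\omega$, with $\theta=z$ if $\omega=0$. Define
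$$
\mc Q:=\dot\theta\,\bigl(\ddot u+4(\kappa+U)u\bigr)-\ddot\theta\,\dot u+\dddot\theta\,u+\varrho\,\theta\,\tilde u .
$$
Since $4\kappa\ddot\theta+\varrho^2\theta=0$, we find
\begin{equation}\label{bdry}
\dot{\mc Q}=\bigl(\theta^{(4)}+4U\ddot\theta+2\dot U\dot\theta\bigr)u=2\Bigl(\dot U+\frac{\gamma\omega^2}z+O(1)\Bigr)u .
\end{equation}
On the other hand $g:=y_\nu/\dot q$ satisfies $\partial_t(\dot q^2\dot g)=-\nu^2\dot q^2g$. As $\dot q^2$ behaves like $z^{-2\mu}$, this gives $g=\alpha_j(1+c\nu^2z^2/2)+O(z^3)$. Hence
$$
Wy_\nu=\dot Ug=\alpha_j\Bigl(\dot U+\frac{\gamma c\nu^2}{z}\Bigr)+O(1).
$$
Comparing with \eqref{bdry}, we obtain
\begin{equation}\label{ipp}
\int_{\Gamma_j}Wy_\nu u\,\dd t=\frac{\alpha_j}2\bigl[\mc Q\bigr]_{m_{j-1}}^{m_j}+\alpha_j\gamma(c\nu^2-\omega^2)\int_{\Gamma_j}\frac uz\,\dd t+\int_{\Gamma_j}O(1)\,u\,\dd t .
\end{equation}
The factor $O(1)$ has a bounded derivative away from $z=0$.

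\emph{Step 3: the three terms of \eqref{ipp}.} By \eqref{approx}, $u$ is bounded, and it equals $e_j\tilde e_je^{\ii(k+l)z}+o(1)$ away from $z=0$. So the last integral tends to $0$.

Near a midpoint, $\mc Q$ is a bilinear form in $(y_k,\dot y_k/k)$ and $(y_l,\dot y_l/k)$ with coefficients $O(k^2)$. By Step 1 we may replace these data by those of the WKB functions, with an error $O(1/k)$. For the WKB functions we have $\mc Q=b\,u$, where $b$ is holomorphic and $O(k^2)$ on a fixed disc around the midpoint. By \eqref{bdry}, $\dot b+(\ii(k+l)+O(1))\,b=O(1)$. Cauchy's inequality on three smaller and smaller discs gives $b=O(k)$, then $b=O(1)$, and finally $b=O(1/k)$. So the boundary terms tend to $0$.

In the middle term we insert \eqref{approx}, with an error $O(k^{-1}\log k)$. We then move the path to the broken line through $t_j+\ii\eta$, on which the integral is $O(1/k)$. The residue of $Y(kz)Y(lz)/z$ at $0$ tends to $(-1)^\mu$. Summing over $j$ we get
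$$
G_\nu(y_\nu)=2\pi\ii(-1)^\mu\gamma\,(c\nu^2-\tau^2)\sum_j\alpha_je_j\tilde e_j+o(1).
$$
Since $\tau^2\ne c\nu^2$, Lemma \ref{ampl} is proved. \hfill$\square$

\section{Appendix: the conformal equations}\label{appB}

Let $(\Sigma,d)$ be exceptional. By rescaling we may assume that $\Sigma$ is the unit sphere. Put $a:=(n-1)/2$, so that $ad=n+1$, and take
$$
V(\varphi)=\frac{a^2\varphi^2}2+\frac{\varphi^d}d .
$$
Let $h$ be a nonzero spherical harmonic of degree one. Its Hessian is $-h$ times the metric. The classical conformal charges are
$$
Q_1:=\int_\Sigma h\Bigl(\frac{\pi^2+|\nabla\varphi|^2+a\varphi^2}2+V(\varphi)\Bigr),\qquad Q_2:=\int_\Sigma(\nabla h\cdot\nabla\varphi-ah\varphi)\,\pi .
$$
Along a solution, integration by parts gives $\dot Q_1=-Q_2$ and
$$
\dot Q_2=Q_1+\int_\Sigma h\,\bigl(a\varphi V'(\varphi)-(n+1)V(\varphi)+a^2\varphi^2\bigr)=Q_1 .
$$
So $F:=Q_1^2+Q_2^2$ is a polynomial first integral.

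On the data $(\varphi,0)$ all the momenta vanish. Among these data, the constants have $F=0$ and realize every small positive energy. But $F\neq0$ at $\varphi=x+\varepsilon h$ when $0<\varepsilon\ll x\ll1$. Hence $F$ is not a function of $H$ and $P$ near $0$, and (ii) fails. Since (ii) was deduced from (i), the conclusion of (i) fails as well.

\end{document}
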